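\documentclass[a4paper,twoside]{article}
\usepackage[british]{babel}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,hyperref}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{miniremark}[theorem]{}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheoremstyle{citing}{3pt}{3pt}{\itshape}{}{}{\textbf.}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{citing}{}

\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Der}{D}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\R}{\mathbf R}
\newcommand{\B}{\mathbf B}
\newcommand{\G}{\mathbf G(n,m)}
\newcommand{\OO}{\mathscr O}
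\newcommand{\ud}{\,\mathrm d}

\title{Pointwise differentiability of higher order for varifolds and their first variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a pointwise elliptic regularity theorem of every order for arbitrary
varifolds. At almost every point having a tangent plane, a varifold has a Taylor
expansion of a given order if and only if its first variation has one of one
order less, in the sense of distributions, and the mass away from the tangent
plane decays at the matching rate. The last condition is void if the support
satisfies a lower mass bound. In particular, a varifold with density at least
one and mean curvature of class $(k,\alpha)$ is rectifiable of class
$(k+2,\alpha)$, whatever its multiplicity, dimension, and codimension. The proof
rests on a variance estimate for the height and on a Calder\'on-Zygmund theorem
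for distributions in which the operator may depend arbitrarily on the point.
\end{abstract}

\paragraph{MSC-classes 2020} 49Q15 (Primary); 35J46, 46F10, 49Q20 (Secondary).

\section{Introduction}

Calder\'on and Zygmund \cite{CZ61} proved that a Taylor expansion of $\Delta u$
at the points of a set forces an expansion of $u$, longer by two orders, at
almost all of these points. Menne \cite{Men21} built a theory of such expansions
for distributions and named two goals for it: an analogue of the
Calder\'on-Zygmund theory for weak solutions of non-linear elliptic equations,
and higher order differentiability of varifolds. We prove such an analogue for
the first variation of an arbitrary varifold. It holds at every order and takes
the form of a necessary and sufficient condition.

For varifolds of higher multiplicity, the two ends of such a theory are known.
If the first variation is a Radon measure, an integral varifold is rectifiable
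of class~$2$ by Menne \cite{Men13}; see also Sch\"atzle \cite{Sch04} and, for
real densities and bounded mean curvature, Santilli \cite{San21}. If the first
variation vanishes, an integral varifold is rectifiable of class~$\infty$ by
Brena, De~Lellis, and Franceschini \cite{BDF25}, with another proof by
Kolasi\'nski \cite{Kol26}. In that case, it is even regular almost everywhere by
\cite{OAI26a}, see also \cite{OAI26b}. We know of no earlier result between these
ends, not even for H\"older continuous mean curvature. Almost everywhere
regularity fails under the hypotheses studied here (see~\ref{rem:sharp}), so
expansions and rectifiability are what one can ask for.

\emph{From now on, $m$ and $n$ are integers with $1\le m<n$, $U$ is an open
subset of $\R^n$, $V$ is an $m$ dimensional varifold in $U$, $k$ is an integer,
$0<\alpha\le1$, and $\gamma=k+\alpha\ge0$.}

\subsection{Differentiability of a varifold and of its first variation}

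For a function $\phi$ on $\R^n\times\G$, let
$\phi_{a,r}(z,S)=\phi(r^{-1}(z-a),S)$, and similarly for functions on Euclidean
spaces. Test functions are smooth and have compact support. We call $a\in U$ a
\emph{planar point} if there are $0<Q(a)<\infty$ and $T(a)\in\G$ such that
\[
 \lim_{r\to0+}r^{-m}V(\phi_{a,r})=Q(a)\textstyle\int_{T(a)}\phi(z,T(a))\ud\mathscr H^m z
 \quad\text{for all test functions $\phi$}.
\]
If $V$ is rectifiable, then $\|V\|$ almost all points are planar.

\begin{citing}[\textbf{Definition}]\upshape
The varifold $V$ is \emph{pointwise differentiable with exponent $\lambda>0$
at~$a$} if there is a varifold $W$, given by a smooth $m$ dimensional submanifold
through $a$ with a smooth positive weight, such that
\[
 (V-W)(\phi_{a,r})=O(r^{m+\lambda})\quad\text{as $r\to0+$}
\]
for each test function $\phi$ on $\R^n\times\G$. The first variation $\delta V$
is \emph{pointwise differentiable with exponent $\gamma$ at~$a$} if there is an
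$\R^n$ valued polynomial $b(z,S)$ such that
\[
 (\delta V+bV)(\theta_{a,r})=O(r^{m+\gamma})\quad\text{as $r\to0+$}
\]
for each test vector field $\theta$. Here,
$(bV)(\theta)=\int b(z,S)\bullet\theta(z)\ud V(z,S)$.
\end{citing}

The second notion is differentiability of order $(k,\alpha)$ in the sense of
\cite{Men21}, with $V$ in place of Lebesgue measure. It does not require
$\delta V$ to be a measure. In both cases, we briefly say ``has exponent''.

\begin{citing}[\textbf{Theorem A} (see \ref{thm:main})]
Suppose $B$ is the set of planar points $a$ at which $\delta V$ has exponent
$\gamma$ and, for every $\epsilon>0$,
\begin{equation}\label{eq:cone}
 \|V\|\{z\in\B(a,r):\dist(z-a,T(a))>\epsilon r\}=O(r^{m+\gamma+1})
 \quad\text{as $r\to0+$}.
\end{equation}

Then, every point at which $V$ has exponent $\gamma+1$ belongs to $B$.
Conversely, $V$ has exponent $\gamma+1$ at $\|V\|$ almost all points of $B$.
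\end{citing}

No integrality, rectifiability, or lower density bound is assumed. For
$\gamma>0$, neither \eqref{eq:cone} nor the exceptional set may be omitted (see
\ref{ex:rays} and \ref{rem:sharp}). Although the expansion of $V$ is only tested
against smooth functions, it has the following geometric meaning.

\begin{citing}[\textbf{Theorem B} (see \ref{thm:whitney})]
The set of points at which $V$ has exponent $\gamma+1$ is a countable union of
sets $A_i$ with the following property: $A_i$ lies in an $m$ dimensional
submanifold of class $(k+2,\alpha)$, and $Q|A_i$ is the restriction of a function
of class $(k+1,\alpha)$ on that submanifold.
\end{citing}

In the usual classes of varifolds, condition \eqref{eq:cone} comes for free.

\begin{citing}[\textbf{Theorem C} (see \ref{cor:measure})]
Suppose $\|\delta V\|$ is a Radon measure, $\boldsymbol\Theta^m(\|V\|,z)\ge1$ for
$\|V\|$ almost all $z$, and $A$ is the set of $a\in U$ for which some polynomial
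$b$ satisfies
\[
 \|\delta V+bV\|\,\B(a,r)=O(r^{m+\gamma})\quad\text{as $r\to0+$}.
\]

Then, $V$ has exponent $\gamma+1$ at $\|V\|$ almost all points of $A$. Moreover,
$\|V\|$ almost all of $A$ is covered by countably many $m$ dimensional
submanifolds of class $(k+2,\alpha)$, and of class $k+3$ if $\alpha=1$.
\end{citing}

If $\delta V=-\mathbf h(V,\cdot)\|V\|$, the condition asks for a Taylor expansion
of the mean curvature in the mean. Thus, \emph{mean curvature of class
$(k,\alpha)$ gives rectifiability of class $(k+2,\alpha)$, and Lipschitzian mean
curvature gives rectifiability of class~$3$}. As $b$ may depend on $S$, the
theorem also applies to varifolds stationary in an ambient submanifold of class
$(k+2,\alpha)$, $k\ge0$. The case $\gamma=0$ contains the covering assertions of
\cite{Men13,San21}, and the case $\delta V=0$ contains all finite orders of the
one in \cite{BDF25}. None of these results is used in the proof.

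\begin{citing}[\textbf{Theorem D} (see \ref{cor:lower})]
Suppose that, locally in $U$, there is $\kappa>0$ with
$\|V\|\,\B(z,s)\ge\kappa s^m$ for $z\in\spt\|V\|$ and $0<s\le\kappa$.

Then, for $\|V\|$ almost all planar points $a$, the varifold $V$ has exponent
$\gamma+1$ at $a$ if and only if $\delta V$ has exponent $\gamma$ at $a$.
\end{citing}

The hypothesis holds for Lipschitzian graphs. It also holds if the density is at
least one almost everywhere and $\delta V=-\mathbf h(V,\cdot)\|V\|$ with
$|\mathbf h(V,\cdot)|^m$ locally summable, see \cite[8.3]{All72}. Theorem~D is
the non-linear counterpart of \cite[Theorem~E$'$]{Men21}, which recovers the
differentiability of a distribution from that of its derivatives.

\subsection{Concept of the proofs and a linear theorem}

We use neither Lipschitz approximation nor multiple valued functions. Instead, we
project the mass and the slope of $V$ to a fixed plane. The two resulting
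distributions satisfy an elliptic system of first order, up to errors which are
quadratic in the distance of $V$ from a smooth model (see \ref{lem:linear}). The
coefficients depend on the point at which the model is taken. The following
theorem handles this; its terms are explained in \ref{mini:calculus}.

\begin{citing}[\textbf{Theorem E} (see \ref{thm:cz})]
Suppose $T$ is a vector valued distribution on $\R^m$, $A\subset\R^m$, and, for
each $a\in A$, there is an elliptic operator $L_a$ of order $l$ with constant
coefficients such that $L_aT$ has exponent $\gamma$ at $a$.

Then, $T$ has exponent $\gamma+l$ at $\mathscr L^m$ almost all points of $A$, and
at all of them if $\alpha<1$.
\end{citing}

No regularity of $a\mapsto L_a$ is required. Related statements are in
\cite{CZ61} for strong solutions, and in \cite[\S\,3]{Men13} and \cite{Liu24} for
negative Sobolev norms.

The quadratic errors are controlled by a variance estimate (see
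\ref{lem:variance}), where the positivity of $V$ enters. Near almost every point,
the height of $V$ over a model differs from its own local mean by an arbitrarily
small fraction of its size. Hence, an expansion with exponent $\lambda$ makes the
quadratic errors as small as $r^{2\lambda}+r^{\gamma+1}$. The linear theorem then
raises the exponent, and finitely many steps lead to $\gamma+1$.

Three ingredients have precedents. A weighted monotonicity formula controls the
oscillation of the height in the proof of Allard's theorem by De~Philippis,
Gasparetto, and Schulze \cite{DGS23}. Comparison with curved models, with an
arbitrarily small decay factor at points of approximate continuity of the
density, is the central idea of \cite{BDF25}. The equation for the projected mass
goes back to Allard \cite[\S\,1]{All86}.

\subsection{Notation}

We follow \cite{Fed69,All72} and identify $S\in\G$ with the orthogonal projection
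onto $S$. Thus, $\delta V(\theta)=\int S\bullet\Der\theta(z)\ud V(z,S)$. Closed
balls are denoted by $\B(a,r)$. Class $(k,\alpha)$ means that the $k$-th
derivative is locally H\"older continuous with exponent $\alpha$. The supremum of
the norms of the derivatives of $\phi$ up to order $i$ is $\nu^i(\phi)$. The
letter $\Gamma$ denotes finite constants which may change from line to line.

\section{Elliptic systems and distributions}

This section fixes a calculus of orders in \ref{mini:calculus} and
\ref{mini:primitive} and proves the linear theorem in \ref{thm:cz}.

\begin{miniremark}\label{mini:calculus}
Suppose $\lambda\in\R$ and $T$ is a distribution on $\R^m$, on $\R^n$, or on
$\R^n\times\G$, with values in a finite dimensional space. We write
$T=\OO(\lambda)$ at $a$ if $T(\phi_{a,r})=O(r^{m+\lambda})$ as $r\to0+$ for each
test function $\phi$. The power $m$ is the same in all three cases. By the
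principle of uniform boundedness, for each compact set there are then $i$ and $M$
with
\[
 |T(\phi_{a,r})|\le Mr^{m+\lambda}\nu^i(\phi)
\]
for all small $r$ and all $\phi$ supported in that set. Consequently,
differentiation in a Euclidean variable lowers $\lambda$ by one. Multiplication
by a smooth function preserves $\lambda$, and raises it by $h$ if the function is
$O(|z-a|^h)$. A smooth function on $\R^m$ is $\OO(\lambda)$ at $a$ if and only if
its derivatives of order less than $\lambda$ vanish there.

A distribution on $\R^m$ \emph{has exponent $\lambda$ at $a$} if it is the sum of
a polynomial (equivalently, a smooth function) and a distribution which is
$\OO(\lambda)$ at $a$. For $\lambda=\gamma$, this is pointwise differentiability
of order $(k,\alpha)$ as in \cite{Men21}. An \emph{elliptic operator of order
$l$} is a homogeneous linear differential operator of order $l\ge1$ with constant
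matrix coefficients whose symbol is injective at every $\zeta\ne0$.

On polynomials of bounded degree, the pairings with finitely many suitable test
functions supported in a given ball define a norm. The equivalence of all norms
on this space, after scaling, will be referred to as \emph{comparing norms}.
\end{miniremark}

\begin{miniremark}\label{mini:primitive}
We use the following case of \cite[Theorem E$'$]{Men21}. \emph{If $\lambda\ge0$
and all first order partial derivatives of a distribution $T$ on $\R^m$ have
exponent $\lambda$ at $a$, then $T$ has exponent $\lambda+1$ at $a$.}
\end{miniremark}

\begin{theorem}\label{thm:cz}
Suppose $T$ is a distribution on $\R^m$ with values in $\R^N$, $A\subset\R^m$,
$\lambda>0$, and, for each $a\in A$, there is an elliptic operator $L_a$ of order
$l$ such that $L_aT$ has exponent $\lambda-l$ at $a$.

Then, the following two statements hold.
\begin{enumerate}
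\item If $\lambda$ is not an integer, $T$ has exponent $\lambda$ at all $a\in A$.
\item If $\lambda\ge l$ is an integer, $T$ has exponent $\lambda$ at
$\mathscr L^m$ almost all $a\in A$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $A$ is bounded and $T$ has compact support. As $\Der^hL_a$ is
elliptic for every $h$, we may also assume $l\ge\lambda$, with equality in case
(2). Then $L_aT=\OO(\lambda-l)$ at $a$. For each $a\in A$, there are $i$ and $M$
with
\begin{equation}\label{eq:allscales}
 |(L_aT)(\phi_{a,s})|\le Ms^{m+\lambda-l}\nu^i(\phi)
 \quad\text{for $0<s<\infty$, $\spt\phi\subset\B(0,1)$};
\end{equation}
in fact, for $s\ge1$, the left side is at most $\Gamma s^{-l}\nu^i(\phi)$ if $i$
is large.

\emph{Step 1: approximation at each scale.} Suppose $\psi$ is a test function
supported in $\B(0,1)$ whose moments up to order $l$ vanish. With $\ell$ the
symbol of $L_a$, define $\phi$ by $\hat\phi=\ell(\ell^*\ell)^{-1}\hat\psi$, so
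that $L_a^*\phi=\psi$. For $|\zeta|\le1$, the derivatives of order $h$ of
$\hat\phi$ are $O(|\zeta|^{1-h})$, and they decay rapidly at infinity. A dyadic
decomposition in $\zeta$ gives an integer $i'$, determined by $i$ and $m$, with
\[
 \|\Der^h\phi(x)\|\le\Gamma(1+|x|)^{-m-1-h}\nu^{i'}(\psi)
 \quad\text{for $h=0,\dots,i$}.
\]
Splitting $\phi$ dyadically in $x$ and using \eqref{eq:allscales}, we obtain
\[
 |T(\psi_{a,r})|=r^l|(L_aT)(\phi_{a,r})|
 \le\Gamma r^l\sum_{h=0}^\infty(2^hr)^{m+\lambda-l}2^{-h(m+1)}\nu^{i'}(\psi)
 \le\Gamma r^{m+\lambda}\nu^{i'}(\psi).
\]
Fix test functions $\phi^\beta$, $|\beta|\le l$, supported in $\B(0,1)$ and dual
to the monomials $x^\beta$. Let $P_{a,r}$ be the polynomial of degree at most $l$
such that $T-P_{a,r}$ annihilates all $\phi^\beta_{a,r}$. Applying the last
estimate to $\psi=\phi-\sum_\beta(\int\phi x^\beta)\phi^\beta$ yields
\begin{equation}\label{eq:zygmund}
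 |(T-P_{a,r})(\phi_{a,r})|\le\Gamma r^{m+\lambda}\nu^{i'}(\phi)
 \quad\text{for $0<r<\infty$, $\spt\phi\subset\B(0,1)$}.
\end{equation}
The constant is uniform if $i$ and $M$ are fixed and $L_a$ stays in a compact set
of elliptic operators.

Comparing norms, we infer
$\|\Der^h(P_{a,r}-P_{a,s})(a)\|\le\Gamma r^{\lambda-h}$ for $r/2\le s\le r$.
Suppose $\lambda$ is not an integer. Then $\Der^hP_{a,r}(a)$ converges at the
rate $r^{\lambda-h}$ if $h<\lambda$, and is $O(r^{\lambda-h})$ if $h>\lambda$.
With \eqref{eq:zygmund}, this proves (1).

\emph{Step 2: gluing.} Now let $\lambda=l$. By Plancherel's theorem, each
elliptic operator $L$ of order $l$ satisfies
$\|\Der^lu\|_{L^2}\le\Lambda\|Lu\|_{L^2}$ for test functions $u$ and some
$\Lambda$. Splitting $A$ into countably many sets, we may assume that $i$ and $M$
are fixed and that, for one such pair $(L,\Lambda)$, all $L_a$ lie in a compact
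set of elliptic operators with $|(L_a-L)u|\le(2\Lambda)^{-1}|\Der^lu|$. The
function $L_aP_{a,r}$ is constant, so \eqref{eq:allscales} and \eqref{eq:zygmund}
give $|L_aP_{a,r}|\le\Gamma$.

Let $d=\dist(\cdot,A)$, $0<\tau\le1$, and
$\rho=\frac1{20}\max\{\tau,\min\{1,d\}\}$. By \cite[3.1.13]{Fed69}, there is a
partition of unity $\zeta_c$ on $\R^m$, indexed by points $c$, with the following
properties. The balls $\B(c,\rho(c))$ are disjoint. The balls $\B(c,10\rho(c))$
contain $\spt\zeta_c$, have bounded overlap, and have comparable radii where they
meet. Finally, $\|\Der^h\zeta_c\|\le\Gamma_h\rho(c)^{-h}$. All constants are
independent of $\tau$. For $d(c)\le3$, choose $a_c\in A$ with
$|c-a_c|\le80\rho(c)$ and let $P_c=P_{a_c,100\rho(c)}$. Fix a test function
$\chi$, equal to $1$ on $\{d\le1\}$ and supported in $\{d\le2\}$, and put
\[
 u_\tau=\chi\textstyle\sum_{d(c)\le3}\zeta_cP_c.
\]
If $\spt\zeta_c$ meets $\spt\zeta_{c'}$, then \eqref{eq:zygmund} and comparing
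norms give $\|\Der^h(P_c-P_{c'})\|\le\Gamma\rho(c)^{l-h}$ on $\spt\zeta_c$.
Hence, $|\Der^lu_\tau-\Der^lP_c|\le\Gamma$ on $\{d<1\}\cap\spt\zeta_c$. On
$\{d\ge1\}$, the derivatives of $u_\tau$ up to order $l$ are bounded
independently of $\tau$. Therefore
\[
 |Lu_\tau|\le\Gamma+(2\Lambda)^{-1}|\Der^lu_\tau|
\]
everywhere. The supports lie in a fixed ball, so $u_\tau$ is bounded in
$W^{l,2}$. Let $u$ be a weak limit along a sequence $\tau\to0+$.

Suppose $a\in A$, $\tau\le r\le1/4$, and $\spt\phi\subset\B(0,1)$. If
$\spt\zeta_c$ meets $\B(a,r)$, then $10\rho(c)\le r$. Summing over these $c$, we
obtain from \eqref{eq:zygmund} that
\[
 |(T-u_\tau)(\phi_{a,r})|\le\textstyle\sum_c|(T-P_c)(\zeta_c\phi_{a,r})|
 \le\Gamma\sum_c\rho(c)^{m+l}\nu^{i'}(\phi)\le\Gamma r^{m+l}\nu^{i'}(\phi).
\]
Thus, $T-u=\OO(l)$ at every $a\in A$. At each Lebesgue point of $\Der^lu$, the
function $u$ has exponent $l$ by \ref{mini:primitive}. This proves (2).
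\end{proof}

\begin{remark}
Step 1 is a Campanato type argument. The use of a Whitney partition to separate a
Sobolev function from a remainder follows the pattern of \cite{CZ61} and
\cite[Theorem F]{Men21}.
\end{remark}

\section{Variance estimate}

In \ref{mini:coordinates}--\ref{lem:reduction}, we reduce Theorem A to a
situation with uniform constants. The variance estimate is \ref{lem:variance}.
Its two consequences for the decay of the excess are \ref{lem:start} and
\ref{lem:gain}.

\begin{miniremark}\label{mini:coordinates}
We write $z=(x,y)\in\R^m\times\R^{n-m}$ and $\pi(z)=x$, and denote the standard
basis of $\R^m\subset\R^n$ by $e_1,\dots,e_m$. For
$\sigma\in\Hom(\R^m,\R^{n-m})$, let $S_\sigma\in\G$ be the graph of $\sigma$ and
$\dot S_\sigma$ the differential at $\sigma$ of $\tau\mapsto S_\tau$. For a real
valued function $\mu$ and a $\Hom(\R^m,\R^{n-m})$ valued function $\Xi$ on
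$\R^m$, define
\[
 L_\sigma(\mu,\Xi)=\Big(\textstyle\sum_{i=1}^m
 \partial_i\big(\mu S_\sigma e_i+\dot S_\sigma(\Xi-\mu\sigma)e_i\big),\
 \curl(\Xi-\mu\sigma)\Big),
\]
where $\curl\Xi=(\partial_i\Xi e_h-\partial_h\Xi e_i)_{i,h}$. We have
$L_0(\mu,\Xi)=(\grad\mu,\operatorname{div}\Xi,\curl\Xi)$, which is elliptic. We
fix $0<\delta\le1/20$ such that $L_\sigma$ is elliptic for $\|\sigma\|\le\delta$.
\end{miniremark}

\begin{miniremark}\label{mini:prepared}
We call $(V,A)$ \emph{prepared} if $V$ is a varifold in $\R^n$ with compact
support, $A$ is a nonempty compact set of planar points, and the following three
conditions hold with $K=\pi[A]$ and $d=\dist(\cdot,K)$.
\begin{enumerate}
\item The limit defining planar points is uniform for $c\in A$, the function $Q$
is continuous on $A$, and $T(c)=S_{\sigma(c)}$ with $\|\sigma(c)\|\le\delta$.
\item There is a positive integer $j$ and, for $c\in A$, a polynomial $b_c$, with
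degree and coefficients bounded by $j$, such that $R_c=\delta V+b_cV$ satisfies
\[
 |R_c(\theta_{c,r})|\le jr^{m+\gamma}\nu^j(\theta)
 \quad\text{for $0<r\le1/j$, $\spt\theta\subset\B(0,1)$}.
\]
\item There is $f:\R^m\to\R^{n-m}$ with $\Lip f\le\delta$ such that $A$ is the
graph of $f|K$ and $|y-f(x)|\le d(x)$ for $(x,y)\in\spt\|V\|$.
\end{enumerate}
In this case, the part of $\spt\|V\|$ over $K$ is $A$. For $c\in A$ and $r>0$, we
have
\begin{equation}\label{eq:cylinder}
 \pi^{-1}[\B(\pi(c),r)]\cap\spt\|V\|\subset\B(c,2r),\qquad
 \|V\|\,\B(c,r)\le\Gamma r^m.
\end{equation}
In particular, $\|V\|\le\Gamma\mathscr H^m$ on $A$. We call $a\in A$ \emph{good}
if $K$ has Lebesgue density $1$ at $\pi(a)$. Thus, $\|V\|$ almost all points of
$A$ are good.
\end{miniremark}

\begin{lemma}\label{lem:reduction}
Suppose $B$ is as in Theorem A.

Then, $\|V\|$ almost all of $B$ is covered by countably many compact sets $A$
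with the following property. After an isometry of $\R^n$, there is a varifold
$V'\le V$ such that $(V',A)$ is prepared and
$\|V-V'\|\,\B(c,r)=O(r^{m+\gamma+1})$ for $c\in A$.
\end{lemma}

\begin{proof}
The assertion is local, so we assume that $U=\R^n$ and $V$ has compact support.
For fixed $j$, the points $c$ admitting a polynomial as in
\ref{mini:prepared}\,(2) form a closed set, and these sets cover $B$ by
\ref{mini:calculus}. The planar points form a Borel set on which $Q$ and $T$ are
Borel functions. By the theorems of Egoroff and Lusin, we can cover $\|V\|$
almost all of $B$ by countably many compact sets $A$ on which
\ref{mini:prepared}\,(2) holds, \eqref{eq:cone} holds uniformly for
$\epsilon=1/8$, the functions $Q$ and $T$ are continuous, and the convergence to
the tangent planes is uniform.

The last property implies $\dist(c'-c,T(c))=o(|c'-c|)$ uniformly for $c,c'\in A$.
Indeed, for fixed $\epsilon>0$, the ball $\B(c',\epsilon|c'-c|)$ has mass
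comparable to $|c'-c|^m$, so it must meet $c+T(c)$ if $|c'-c|$ is small. After
subdividing $A$ and rotating, we therefore have \ref{mini:prepared}\,(1), and $A$
is the graph of $f|K$ for some $f$ with $\Lip f\le\delta$ by Kirszbraun's theorem.
Let $V'$ be the restriction of $V$ to $\{(x,y):|y-f(x)|\le d(x)\}$.

Suppose $a\in A$, $r$ is small, and $z\in\B(a,r)$ satisfies $t=|y-f(x)|>d(x)$.
Then $s<t\le2s$ for some $s=2^{-h}r$ with $h\ge0$. Take a maximal $s$ separated
subset of $K\cap\B(\pi(a),3r)$. It has at most $\Gamma(r/s)^m$ elements. One of
them, say $\pi(c)$ with $c\in A$, satisfies $|x-\pi(c)|\le3s$. Hence
\[
 |z-c|\le4s,\qquad
 \dist(z-c,T(c))\ge(s-6\delta s)(1+\delta^2)^{-1/2}>s/2.
\]
Using \eqref{eq:cone} at these points $c$ and summing over $h$, we get
\[
 \|V-V'\|\,\B(a,r)\le\Gamma\textstyle\sum_s(r/s)^ms^{m+\gamma+1}
 \le\Gamma r^{m+\gamma+1},
\]
uniformly for $a\in A$. This estimate shows that \ref{mini:prepared}\,(1) and (2)
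pass from $V$ to $V'$, with a larger $j$.
\end{proof}

\begin{miniremark}\label{mini:excess}
Suppose $(V,A)$ is prepared, $a\in A$, and $p$ is a smooth $\R^{n-m}$ valued
function near $\pi(a)$. We write $F(z)=y-p(x)$ and $S(x)=S_{\Der p(x)}$, and put
\[
 H_p(r)=r^{-m-2}\textstyle\int_{\B(a,r)}|F|^2\ud\|V\|,\quad
 E_p(r)=H_p(r)+r^{-m}\int_{\B(a,r)\times\G}|S-S(x)|^2\ud V.
\]
The kernel of $\Der F(z)$ is $S(x)$ and its singular values are at least $1$.
Hence, $|S-S(x)|\le\sqrt2\,|\Der F(z)\circ S|$. For $c\in A$ and smooth $g$, let
\[
 \Delta_cg(z,S)=S\bullet\Der^2g(z)+b_c(z,S)\bullet\grad g(z),\qquad
 N_c(x)=\Delta_cF((x,p(x)),S(x)),
\]
where $\Delta_c$ acts on $F$ componentwise. For test functions $\Psi$, we have
Green's identity
\begin{equation}\label{eq:green}
 R_c(g\grad\Psi-\Psi\grad g)=\textstyle\int g\Delta_c\Psi-\Psi\Delta_cg\ud V.
\end{equation}
We fix a smooth nonincreasing function $\varphi$ on $[0,\infty)$ which is
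constant near $0$, positive on $[0,1)$, zero on $[1,\infty)$, and satisfies
$\int\varphi(|x|)\ud\mathscr L^mx=1$.

A \emph{model at $a$} is a pair $(p,q)$ of smooth functions near $\pi(a)$ with
$F(a)=0$, $\Der p(\pi(a))=\sigma(a)$, and $q>0$. Its varifold is given by
\[
 W(\phi)=\textstyle\int\phi((x,p(x)),S(x))q(x)\ud\mathscr L^mx,
\]
the integral being over a small ball about $\pi(a)$. Clearly, $V$ has exponent
$\lambda>0$ at $a$ if and only if $V-W=\OO(\lambda)$ at $a$ for some model.
\end{miniremark}

\begin{lemma}\label{lem:variance}
Suppose $(V,A)$ is prepared, $a\in A$ is good, and $1\le\Lambda<\infty$.

Then, there is $\Gamma<\infty$ and, for each $\epsilon>0$, a number $r_0>0$ with
the following property. If $0<r\le r_0$, $|F(a)|\le\Lambda r$,
$\|\Der^hp\|\le\Lambda$ on $\B(\pi(a),2r)$ for $h=1,\dots,j+1$, and
\begin{gather*}
 \varrho=r\sup\{|N_c(x)|:c\in A\cap\B(a,r),\ x\in\B(\pi(a),2r)\},\\
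 v(z)=Q(a)^{-1}r^{-m}\textstyle\int\varphi(|z'-z|/r)F(z')\ud\|V\|z'
 \quad\text{for $z\in\B(a,r)$},
\end{gather*}
then
\begin{align}
 r^{-m-2}\textstyle\int_{\B(a,r/8)}|F-v|^2\ud\|V\|
 &\le\epsilon H_p(2r)+\Gamma(\varrho^2+r^{\gamma+1}),\label{eq:variance}\\
 E_p(r/2)&\le\Gamma(H_p(2r)+\varrho^2+r^{\gamma+1}).\label{eq:caccioppoli}
\end{align}
\end{lemma}

\begin{proof}
Let $0<\eta\le1$. Take $r\le\min\{\eta,1/j\}$ so small that
$\mathscr L^m(\B(\pi(a),r)\setminus K)\le\eta r^m$ and, for $c\in A\cap\B(a,r)$,
\[
 |Q(c)-Q(a)|\le\eta,\qquad
 \big|r^{-m}\textstyle\int\varphi(|z-c|/r)\ud\|V\|z-Q(c)\big|\le\eta.
\]
Constants will not depend on $\eta$, $r$, or $p$. We transform $\B(a,r)$ to
$\B(0,1)$ and keep the notation. Thereby, $F$ and $v$ are divided by $r$, and
$b_c$ and $N_c$ are multiplied by $r$. Now $F$ is bounded on $\B(0,2)$ with its
derivatives up to order $j+1$. The quantities $\Der^2p$, $b_c$, and $\Lip b_c$
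are bounded by $\Gamma r$ on the relevant bounded sets, and $|N_c|\le\varrho$.
With $\omega=r^{\gamma+1}\le\eta$, condition \ref{mini:prepared}\,(2) becomes
\[
 |R_c(\theta_{c,s})|\le j\omega s^{m+\gamma}\nu^j(\theta)
 \quad\text{for $0<s\le1$, $\spt\theta\subset\B(0,1)$}.
\]
Abbreviate $D=\int_{\B(0,2)}|F|^2\ud\|V\|+\eta^{-1}\varrho^2+\omega$. Then
$|v|^2\le\Gamma D$ on $\B(0,1)$.

\emph{Step 1: a mean value inequality.} Suppose $c\in A\cap\B(0,1)$,
$w\in\R^{n-m}$, and $g=|F-w|^2$. Comparing $(z,S)$ with $((x,p(x)),S(x))$, we see
that $|\Delta_cF|\le\varrho+\Gamma r(|F|+|\Der F\circ S|)$ over $\B(0,2)$. Hence
\begin{equation}\label{eq:sub}
\begin{split}
 \Delta_cg&=2|\Der F\circ S|^2+2(F-w)\bullet\Delta_cF\\
 &\ge|\Der F\circ S|^2-\Gamma\eta(g+|w|^2)-\eta^{-1}\varrho^2.
\end{split}
\end{equation}
For $0<s\le1$, put $t=|z-c|/s$ and
\[
 I(s)=s^{-m}\textstyle\int g\,\varphi(t)\ud\|V\|,\qquad
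 \Psi(z)=s^2\int_t^\infty\tau\varphi(\tau)\ud\tau.
\]
We have $0\le\Psi\le s^2\varphi(t)$ and $\grad\Psi=-\varphi(t)(z-c)$. Since
$\varphi'\le0$, this gives $S\bullet\Der^2\Psi\le-m\varphi(t)-t\varphi'(t)$.
Therefore, by \eqref{eq:green},
\begin{align*}
 s^{m+1}I'(s)&\ge\textstyle\int g\,S\bullet\Der^2\Psi\ud V\\
 &=R_c(g\grad\Psi-\Psi\grad g)
 +\textstyle\int\Psi\Delta_cg-g\,b_c\bullet\grad\Psi\ud V.
\end{align*}
The term with $R_c$ has modulus at most $\Gamma\omega s^{m+\gamma+1}(1+|w|^2)$.
With \eqref{eq:sub} and \eqref{eq:cylinder}, it follows that
$I'\ge-\Gamma\eta(I+|w|^2)-\Gamma(\eta^{-1}\varrho^2+\omega)$. As
$I(1)\le\Gamma(D+|w|^2)$, integration yields
\begin{equation}\label{eq:mean}
 I(s)\le I(1)+\Gamma\eta|w|^2+\Gamma D\quad\text{for $0<s\le1$}.
\end{equation}
Moreover, \eqref{eq:green} and \eqref{eq:sub} with $c=0$, $w=0$, and $s=\eta=1$
give \eqref{eq:caccioppoli}.

\emph{Step 2: the points of $A$.} Taking $w=0$ in \eqref{eq:mean}, we obtain
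\begin{equation}\label{eq:nonconc}
 |F(c)|^2\le\Gamma D,\qquad
 \textstyle\int_{\B(c,s/2)}|F|^2\ud\|V\|\le\Gamma Ds^m\quad\text{for $0<s\le1$}.
\end{equation}
For general $w$, we have $I(s)\to Q(c)|F(c)-w|^2$ as $s\to0+$, and
\[
 I(1)\le\Gamma D-2Q(a)\,w\bullet v(c)+(Q(c)+\eta)|w|^2.
\]
The terms $Q(c)|w|^2$ cancel in \eqref{eq:mean}, and we are left with
\[
 2w\bullet\big(Q(a)v(c)-Q(c)F(c)\big)\le\Gamma\eta|w|^2+\Gamma D
 \quad\text{for all $w$}.
\]
Optimising in $w$ gives $|Q(a)v(c)-Q(c)F(c)|^2\le\Gamma\eta D$. By
\eqref{eq:nonconc} and $|Q(c)-Q(a)|\le\eta$, we conclude
\[
 |F(c)-v(c)|^2\le\Gamma\eta D\quad\text{for $c\in A\cap\B(0,1)$}.
\]

\emph{Step 3: the remaining points.} The rest of $\B(0,1/8)\cap\spt\|V\|$ lies
over $\B(0,1/8)\setminus K$. By Vitali's covering lemma, there are points $x_i$
in the latter set such that, with $d_i=d(x_i)\le1/8$, the balls $\B(x_i,d_i/2)$
cover it and the balls $\B(x_i,d_i/10)$ are disjoint. The smaller balls lie in
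$\B(0,1)\setminus K$, so $\sum d_i^m\le\Gamma\eta$. Choose $c_i\in A\cap\B(0,1)$
with $|x_i-\pi(c_i)|=d_i$. By \eqref{eq:cylinder}, the part of $\spt\|V\|$ over
$\B(x_i,d_i/2)$ lies in $\B(c_i,3d_i)$. Using \eqref{eq:nonconc} with $s=6d_i$,
we infer
\[
 \textstyle\int_{\B(0,1/8)\setminus A}|F|^2+|v|^2\ud\|V\|
 \le\Gamma D\sum d_i^m\le\Gamma\eta D.
\]
Together with Step 2, this bounds the left side of \eqref{eq:variance} by
$\Gamma\eta D$. It remains to choose $\eta$ small in terms of $\epsilon$.
\end{proof}

\begin{lemma}\label{lem:start}
Suppose $(V,A)$ is prepared, $a\in A$ is good, and $p$ is the affine function
with graph $a+T(a)$.

Then, $E_p(r)=O(r^{1/2})$.
\end{lemma}

\begin{proof}
As $a$ is planar, every affine function $\ell$ on $\R^m$ satisfies
\begin{equation}\label{eq:affine}
 r^{-2}|\ell(\pi(a))|^2+\|\Der\ell\|^2
 \le\Gamma r^{-m-2}\textstyle\int_{\B(a,r)}|\ell(x)|^2\ud\|V\|
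\end{equation}
for small $r$. Let $e(r)$ be the minimum of $H_\ell(r)$ over affine $\ell$,
attained at $p_r$. Then $e(r)\le H_p(r)\to0$. By \eqref{eq:affine}, both
$r^{-1}(p_r-p)(\pi(a))$ and $\Der(p_r-p)$ tend to zero.

We apply \ref{lem:variance} to $p_{2r}$, noting $\varrho\le\Gamma r$, and
abbreviate $e=e(2r)$. The function $v$ satisfies
$\|\Der^hv\|\le\Gamma r^{1-h}e^{1/2}$ for $h\le2$. Let $\tilde v$ be its affine
Taylor polynomial at $a$, and $\ell(x)=p_{2r}(x)+\tilde v(x,p_{2r}(x))$. Then
\[
 |y-\ell(x)|\le|F-v|+\Gamma e^{1/2}(r^{-1}|z-a|^2+|F|)\quad\text{on $\B(a,r)$}.
\]
Hence, for $0<\tau\le1/8$, estimate \eqref{eq:variance} gives
\[
 e(\tau r)\le\Gamma\tau^2e+\Gamma\tau^{-m-2}\big((\epsilon+e)e+r\big).
\]
Choosing first $\tau$ and then $\epsilon$, we get
$e(\tau r)\le(\tau/2)e(2r)+\Gamma r$ for small $r$. Iteration yields
$e(r)=O(r^{1/2})$. Applying \eqref{eq:affine} to $p_r-p_{r/2}$ and summing over
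dyadic radii, we obtain $(p_r-p)(\pi(a))=O(r^{5/4})$ and
$\Der(p_r-p)=O(r^{1/4})$. Thus, $H_p(r)=O(r^{1/2})$, and \eqref{eq:caccioppoli}
completes the proof.
\end{proof}

\begin{lemma}\label{lem:gain}
Suppose $(V,A)$ is prepared, $a\in A$ is good, $0<\lambda\le\gamma+1$, and the
varifold $W$ of a model $(p,q)$ satisfies $V-W=\OO(\lambda)$ at $a$.

Then, $E_p(r)=O(r^\kappa)$, where $\kappa=\min\{2\lambda,\gamma+1\}$.
\end{lemma}

\begin{proof}
We apply \ref{lem:variance} to $p$. Since $F$ vanishes at $a$ and on $\spt\|W\|$,
we may replace $V$ by $V-W$ in the definition of $v$ and obtain
$|v|\le\Gamma r^{1+\lambda}$.

To estimate $\varrho$, suppose $c\in A\cap\B(a,r)$, $\phi$ is a test function on
$\R^m$, and $F^h$ is a component of $F$. Let
$\theta=\phi_{\pi(a),r}\grad F^h$, cut off in $y$ at scale $r$ away from the
supports of $\|V\|$ and $\|W\|$; this is possible by \eqref{eq:cylinder}. As
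$\grad F^h$ is normal to the graph of $p$, we have
\[
 \textstyle\int\phi_{\pi(a),r}N_c^hq\ud\mathscr L^m=(\delta W+b_cW)(\theta)
 =R_c(\theta)-(V-W)(S\bullet\Der\theta+b_c\bullet\theta).
\]
The right side is $O(r^{m+\gamma}+r^{m+\lambda-1})=O(r^{m+\lambda-1})$, uniformly
in $c$. The derivatives of each order of $N_cq$ are bounded near $\pi(a)$,
uniformly in $c$. We replace $N_cq$ by its Taylor polynomial of a degree
exceeding $\lambda$ and compare norms. This gives $|N_c|\le\Gamma r^{\lambda-1}$
on $\B(\pi(a),2r)$, that is, $\varrho\le\Gamma r^\lambda$.

Now \eqref{eq:variance}, with $\epsilon$ small, yields
$H_p(r/8)\le\frac12\,16^{-\kappa}H_p(2r)+\Gamma r^\kappa$ for small $r$. By
iteration, $H_p(r)=O(r^\kappa)$, and \eqref{eq:caccioppoli} completes the proof.
\end{proof}

\section{Differentiability theory}

We linearise the first variation in \ref{lem:linear}, prove Theorems A--D in
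\ref{thm:main}--\ref{cor:lower}, and discuss their sharpness in \ref{ex:rays} and
\ref{rem:sharp}.

\begin{miniremark}\label{mini:marginals}
Fix a smooth map $\xi:\G\to\Hom(\R^m,\R^{n-m})$ with $\xi(S_\tau)=\tau$ for
$\|\tau\|\le1$. For a smooth function $\Phi$ on $\R^n\times\G$ and a finite signed
measure $Z$ with compact support there, let $[\Phi]_Z$ be the distribution
$\phi\mapsto\int\phi(x)\Phi(z,S)\ud Z(z,S)$ on $\R^m$. If $(V,A)$ is prepared, its
\emph{projected mass} and \emph{projected slope} are
\[
 \mu=[1]_V,\qquad\Xi=[\xi]_V.
\]
These do not depend on the choice of a point of $A$.
\end{miniremark}

\begin{lemma}\label{lem:linear}
Suppose $(V,A)$ is prepared, $a\in A$, $(p,q)$ is a model at $a$ with varifold
$W$, $0\le\lambda<\kappa\le\min\{\lambda,\gamma\}+1$, and
\[
 V-W=\OO(\lambda)\ \text{at $a$},\qquad E_p(r)=O(r^\kappa).
\]

Then, the following two statements hold.
\begin{enumerate}
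\item The distribution $L_{\sigma(a)}(\mu,\Xi)$ has exponent $\kappa-1$ at
$\pi(a)$.
\item If $\mu$ and $\Xi$ have exponent $\kappa$ at $\pi(a)$, then $V$ has exponent
$\kappa$ at $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z=V-W$, $\sigma=\sigma(a)$, and $b=b_a$. All orders refer to the point
$\pi(a)$. By \eqref{eq:cylinder}, test functions of $x$ may be cut off in $y$ at
the same scale. The distributions $[\Phi]_W$ are smooth near $\pi(a)$. We begin
with three rules for smooth $\Phi$.
\begin{enumerate}
\item[(a)] If $h\ge0$ is an integer and $\Phi=O(|z-a|^h)$, then
$[\Phi]_Z=\OO(\lambda+h)$.
\item[(b)] If $\Phi(a,\cdot)$ and its differential vanish at $T(a)$, then
$[\Phi]_Z=\OO(\kappa)$.
\item[(c)] If $\Phi(a,T(a))=0$, then $[F\Phi]_Z=\OO(\kappa+1)$.
\end{enumerate}
Rule (a) follows from \ref{mini:calculus}. For (b), Taylor's formula gives
\[
 \Phi(z,S)=\Phi(z,S(x))+\Phi_1(z)\big(\xi(S)-\Der p(x)\big)+O(|S-S(x)|^2)
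\]
with $\Phi_1$ smooth and $\Phi_1(a)=0$. The first two terms contribute
$\OO(\lambda+1)$ by (a). The remainder vanishes on $\spt W$, and its integral
with respect to $V$ is controlled by $E_p$. For (c), write
$\Phi(z,S)=\Phi(z,S(x))+O(|S-S(x)|)$. The first term contributes
$\OO(\lambda+2)$ by (a), and the second is controlled by
$2|F|\,|S-S(x)|\le r(r^{-2}|F|^2+|S-S(x)|^2)$.

\emph{Balance of forces.} Testing $R_a$ with $\phi(x)e$ for $e\in\R^n$, we get
\[
 -\textstyle\sum_i\partial_i[Se_i]_V+[b]_V=\OO(\gamma).
\]
By (a), $[b]_V$ has exponent $\lambda\ge\kappa-1$. Applying (b) to
$Se_i-S_\sigma e_i-\dot S_\sigma(\xi(S)-\sigma)e_i$ shows that
$[Se_i]_V-\mu S_\sigma e_i-\dot S_\sigma(\Xi-\mu\sigma)e_i$ has exponent
$\kappa$. Hence, the first component of $L_\sigma(\mu,\Xi)$ has exponent
$\kappa-1$.

\emph{The slope is a gradient.} Testing $R_a$ with $\phi(x)F^l(z)e_i$ for the
components $F^l$ of $F$, and using $F(a)=0$, we get
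\[
 -\textstyle\sum_h\partial_h[F\,(Se_h\bullet e_i)]_V+[\Der F(Se_i)]_V
 +[F\,(b\bullet e_i)]_V=\OO(\gamma+1).
\]
All three integrands vanish on $\spt W$, so we may replace $V$ by $Z$. Let
$Y=[F]_V$ and $G^{ih}=S_\sigma e_h\bullet e_i$. The matrix $G$ is positive
definite. By (a), the third term is $\OO(\lambda+1)$. By (c),
$[F\,(Se_h\bullet e_i)]_V=G^{ih}Y+\OO(\kappa+1)$. For $S=S_\tau$, we have
$\Der F(Se_i)=(\tau-\Der p)\,\pi(S_\tau e_i)$. So (b) gives
$[\Der F(Se_i)]_V=\sum_hG^{ih}[\xi-\Der p]_Ve_h+\OO(\kappa)$. Inverting $G$, we
conclude
\begin{equation}\label{eq:gradient}
 \Der Y=\Xi-\mu\Der p+\OO(\kappa).
\end{equation}
By (a), $\mu(\Der p-\sigma)$ has exponent $\lambda+1\ge\kappa$. Taking the curl
of \eqref{eq:gradient} thus shows that $\curl(\Xi-\mu\sigma)$ has exponent
$\kappa-1$. This proves (1).

\emph{The new model.} Under the hypothesis of (2), $\Der Y$ has exponent $\kappa$
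by \eqref{eq:gradient}. By \ref{mini:primitive}, there are polynomials $u$ and
$q'$ with
\[
 Y=u+\OO(\kappa+1),\qquad\mu=q'+\OO(\kappa).
\]
As $a$ is planar, $q'(\pi(a))>0$. We have $Y=\OO(\lambda+1)$ by (a), and
$Y=\OO(1+\kappa/2)$ by H\"older's inequality and the bound on $H_p$. The
polynomial $u$ inherits both orders. Hence, with $p'=p+u/q'$, the pair $(p',q')$
is a model and $E_{p'}(r)=O(r^\kappa)$. Moreover, with $F'=y-p'(x)$,
\begin{align*}
 [F']_V&=(Y-u)-(u/q')(\mu-q')=\OO(\kappa+1),\\
 [\xi-\Der p']_V&=\Der u-q'\Der(u/q')+\OO(\kappa)
 =(u/q')\Der q'+\OO(\kappa)=\OO(\kappa),
\end{align*}
where we used \eqref{eq:gradient} and $\lambda+1\ge\kappa$.

Finally, let $\phi$ be a test function on $\R^n\times\G$. We expand $\phi_{a,r}$
in $(y,S)$ about $(p'(x),S_{\Der p'(x)})$:
\[
 \phi_{a,r}=\phi^0+\phi^1r^{-1}F'+\phi^2(\xi-\Der p')
 +O\big(r^{-2}|F'|^2+|S-S_{\Der p'(x)}|^2\big).
\]
As functions of $r^{-1}(x-\pi(a))$, the coefficients $\phi^h$ stay in a bounded
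set of test functions, and the remainder is supported over a ball of radius
$\Gamma r$ about $\pi(a)$. The varifold $W'$ of $(p',q')$ satisfies
$W'(\phi_{a,r})=\int\phi^0q'\ud\mathscr L^m$. The preceding estimates therefore
give $V-W'=\OO(\kappa)$ at $a$.
\end{proof}

\begin{theorem}\label{thm:main}
Suppose $B$ is the set of planar points at which $\delta V$ has exponent $\gamma$
and \eqref{eq:cone} holds for every $\epsilon>0$.

Then, $B$ contains every point at which $V$ has exponent $\gamma+1$, and $V$ has
exponent $\gamma+1$ at $\|V\|$ almost all points of $B$.
\end{theorem}

\begin{proof}
Suppose $V-W=\OO(\gamma+1)$ at $a$, where $W$ is given by a submanifold $M$ and a
weight $\vartheta$. Then $a$ is planar. Nonnegative test functions vanishing near
$T(a)\times\G$ yield \eqref{eq:cone}. Near $a$, we have $\delta W+b_0W=0$, where
$b_0$ is a smooth extension of $\mathbf h(M,\cdot)+\grad_M\log\vartheta$. If $b$
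is a Taylor polynomial of $b_0$ at $a$ of degree at least $\gamma$, then
\[
 \delta V+bV=\delta(V-W)+b(V-W)+(b-b_0)W=\OO(\gamma).
\]
Thus, $a\in B$.

For the converse, \ref{lem:reduction} allows us to assume that $(V,A)$ is
prepared and to consider only the good points $a\in A$. By \ref{lem:start}, the
hypotheses of \ref{lem:linear} hold with $\lambda=0$, $\kappa=1/2$, and an affine
model. By \ref{lem:linear}\,(1), \ref{thm:cz}\,(1), and \ref{lem:linear}\,(2),
the varifold $V$ has exponent $1/2$ at $a$.

Suppose $V$ has exponent $\lambda$ at $a$, where $0<\lambda<\gamma+1$. The same
three results, with \ref{lem:gain} in place of \ref{lem:start}, show that $V$ has
every non-integer exponent $\kappa$ with
\[
 \lambda<\kappa\le\min\{2\lambda,\lambda+1,\gamma+1\}.
\]
By finitely many such steps, $V$ has each non-integer exponent not exceeding
$\gamma+1$ at every good point. This settles the case $\alpha<1$.

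If $\gamma$ is an integer, we take $\lambda=\gamma+1/2$ and $\kappa=\gamma+1$. By
\ref{lem:gain} and \ref{lem:linear}\,(1), $L_{\sigma(a)}(\mu,\Xi)$ has exponent
$\gamma$ at $\pi(a)$ for every good $a$. By \ref{thm:cz}\,(2), $\mu$ and $\Xi$
have exponent $\gamma+1$ at $\mathscr L^m$ almost all points of $K$. As
$\|V\|\le\Gamma\mathscr H^m$ on the Lipschitzian graph $A$, the conclusion follows
from \ref{lem:linear}\,(2).
\end{proof}

\begin{theorem}\label{thm:whitney}
Suppose $A$ is the set of points at which $V$ has exponent $\gamma+1$.

Then, $A$ is a countable union of sets, each of which lies in an $m$ dimensional
submanifold of class $(k+2,\alpha)$ and on each of which $Q$ agrees with a
function of class $(k+1,\alpha)$ on that submanifold.
\end{theorem}

\begin{proof}
Near each $a\in A$, the comparison varifold $W_a$ is a weighted graph over a
coordinate plane. It is given by functions $p_a$ and $q_a$ through the formula in
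\ref{mini:excess}. By Taylor's formula, we may take these to be polynomials of
degree at most $k+2$ and $k+1$. After a countable decomposition of $A$, the plane
is $\R^m$, the coefficients are uniformly bounded, $q_a$ is uniformly positive on
a ball of fixed radius about $\pi(a)$, the estimate for $V-W_a$ in
\ref{mini:calculus} is uniform, and $A$ has diameter as small as these bounds
require.

Suppose $a,c\in A$ and $r=|a-c|>0$. Both graphs over $\B(\pi(a),r)$ lie in
$\B(a,\Gamma r)$. We test $W_a-W_c=(V-W_c)-(V-W_a)$ with $\phi_{\pi(a),r}(x)$ and
with $\phi_{\pi(a),r}(x)(y-p_c(x))$, both cut off in $y$ at scale $r$. For
$\spt\phi\subset\B(0,1)$, this gives
\[
 \textstyle\int\phi_{\pi(a),r}(q_a-q_c)\ud\mathscr L^m=O(r^{m+\gamma+1}),\quad
 \int\phi_{\pi(a),r}(p_a-p_c)q_a\ud\mathscr L^m=O(r^{m+\gamma+2})
\]
uniformly in $a$ and $c$. Comparing norms, we obtain on $\B(\pi(a),r)$ that
\[
 \|\Der^h(q_a-q_c)\|\le\Gamma r^{\gamma+1-h},\qquad
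 \|\Der^h(p_a-p_c)\|\le\Gamma r^{\gamma+2-h}\qquad\text{for all $h$}.
\]
In particular, $r\le\Gamma|\pi(a)-\pi(c)|+\Gamma r^{\gamma+2}$, and so
$r\le\Gamma|\pi(a)-\pi(c)|$. Thus, $\pi|A$ is injective, and the polynomials
satisfy Whitney's conditions on $\pi[A]$, hence on its closure. Whitney's
extension theorem \cite[VI.2.3]{Ste70} provides $f$ of class $(k+2,\alpha)$ and
$q$ of class $(k+1,\alpha)$ with these jets. The graph of $f$ contains $A$, and
$Q=q\det(1+\Der f^*\Der f)^{-1/2}$ on $A$.
\end{proof}

\begin{corollary}\label{cor:measure}
Suppose $V$ and $A$ are as in Theorem C.

Then, $V$ has exponent $\gamma+1$ at $\|V\|$ almost all points of $A$, and
$\|V\|$ almost all of $A$ is covered by countably many $m$ dimensional
submanifolds of class $(k+2,\alpha)$, and of class $k+3$ if $\alpha=1$.
\end{corollary}

\begin{proof}
By Allard's rectifiability theorem \cite[5.5]{All72}, $\|V\|$ almost all points
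are planar. Let $a\in A$ be planar and $R=\delta V+bV$. Clearly, $\delta V$ has
exponent $\gamma$ at $a$. We verify \eqref{eq:cone} for $0<\epsilon\le1$. Denote
the set occurring there by $C_r$. As $a$ is planar,
$\|V\|\,\B(z,\epsilon r/2)=o(r^m)$ uniformly for $z\in C_r$.

Suppose $z\in C_r$ has density at least $1$ and
$r\|R\|\,\B(z,s)\le\|V\|\,\B(z,s)$ for all $0<s\le\epsilon r/2$. Then
$\|\delta V\|\,\B(z,s)\le(r^{-1}+\Gamma)\|V\|\,\B(z,s)$ for these $s$. By
\cite[5.1\,(3)]{All72}, the function
$s^{-m}\|V\|\,\B(z,s)\exp((r^{-1}+\Gamma)s)$ is nondecreasing. This gives
$\|V\|\,\B(z,\epsilon r/2)\ge\Gamma^{-1}(\epsilon r)^m$, which is impossible for
small $r$. Hence, $\|V\|$ almost every $z\in C_r$ is the centre of a ball in
$\B(a,2r)$ whose $\|V\|$ measure is less than $r$ times its $\|R\|$ measure.
Besicovitch's covering theorem yields
\[
 \|V\|(C_r)\le\Gamma r\|R\|\,\B(a,2r)=O(r^{m+\gamma+1}).
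\]
We now apply \ref{thm:main} and \ref{thm:whitney}. For $\alpha=1$, a function of
class $(k+2,1)$ agrees with one of class $k+3$ outside a set of arbitrarily small
measure, see \cite[3.1.15]{Fed69}.
\end{proof}

\begin{corollary}\label{cor:lower}
Suppose $V$ satisfies the lower mass bound of Theorem D.

Then, at $\|V\|$ almost all planar points, $V$ has exponent $\gamma+1$ if and only
if $\delta V$ has exponent $\gamma$.
\end{corollary}

\begin{proof}
At a planar point, $\|V\|\,\B(z,\epsilon r/2)=o(r^m)$ uniformly for $z$ in the
set occurring in \eqref{eq:cone}. For small $r$, that set therefore does not meet
$\spt\|V\|$, and \ref{thm:main} applies.
\end{proof}

\begin{example}\label{ex:rays}
There is a stationary rectifiable varifold which is not rectifiable of class
$(2,\beta)$ for any $\beta>0$. Hence, for $\gamma>0$, neither \eqref{eq:cone} in
Theorem A nor the density bound in Theorem C may be omitted.

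In fact, let $w(x)=2^{-i}i^{-2}$ if $x\in(0,1)$ is an odd multiple of $2^{-i}$,
and let $f$ be a convex function on $(0,1)$ with $f''=\sum w(x)\delta_x$. In
$(0,1)\times\R$, let $V$ be the sum of the graph of $f$ with weight
$(1+f'^2)^{1/2}$ and the rays $\{x\}\times(-\infty,f(x))$ with weights $w(x)$.
The weights of the rays are summable, and
\[
 \delta V(\theta)=\textstyle\int_0^1(1,f'(x))\bullet
 \frac{\mathrm d}{\mathrm dx}\theta(x,f(x))\ud x+\sum w(x)\theta_2(x,f(x))=0.
\]
Suppose $f$ agrees with a function $g$ of class $(2,\beta)$ on a set of positive
measure. As $f''$ is singular, we have $f'=g'$ and $g''=0$ on a set $C$ of
positive measure. Let $x$ be a point of $C$ at which $C$ has density $1$. For
large $i$, there is $x'\in C$ with $2^{2-i}\le x'-x\le2^{3-i}$. Then
\[
 2^{-i}i^{-2}\le f'(x')-f'(x)=g'(x')-g'(x)\le\Gamma2^{-i(1+\beta)},
\]
which is false for large $i$.
\end{example}

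\begin{remark}\label{rem:sharp}
The exceptional set in Theorem A is needed for $\gamma>0$ even if $V$ is
stationary and integral. The complex curve $\{y^2=x^3\}$ has a planar point at
the origin, but the slopes of its two sheets differ by $3|x|^{1/2}$. Testing with
$|S-S(x)|^2$ shows that it has no exponent greater than $1$ there.

Moreover, the conclusions cannot be upgraded to regularity in a neighbourhood.
Let $f\ge0$ be a smooth function on $\R^m$ whose zero set is nowhere dense and of
positive measure, and let $V$ be the sum of the graphs of $f$ and $-f$. At the
density points of the zero set, $f$ vanishes to infinite order. So the condition
of Theorem C holds almost everywhere for every $\gamma$. Yet the singular set of
$V$ has positive measure.
\end{remark}

\end{document}
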